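\documentclass[reqno,a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aub}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Ma\~n\'e's conjecture for hyperbolic Aubry sets\\ in the smooth topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mather's minimizing measures solve the transport problem for a Lagrangian cost in which the two marginals are equal and otherwise free. Ma\~n\'e conjectured that, for a generic smooth potential, the solution is carried by one periodic orbit or fixed point. We prove this in the $C^\infty$ topology, in every dimension, whenever the Aubry set is hyperbolic. The conjecture is thereby reduced to the density of hyperbolicity, and established near Anosov critical energy levels. These results follow from an almost sure statement for Gaussian random potentials.
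\end{abstract}

\section{Introduction}

Monge asked for the cheapest way of moving one distribution of mass onto another. Suppose that the cost of going from $x$ to $y$ is the least action
$$
c_{t,L}(x,y)=\inf\Bigl\{\int_0^tL(\gamma,\dot\gamma)\,ds\ \Big|\ \gamma(0)=x,\ \gamma(t)=y\Bigr\}
$$
of a Tonelli Lagrangian $L$ on a manifold $M$. Then his question has a very satisfactory answer. Extending the theorems of Brenier \cite{brenier} and McCann \cite{mccann}, Bernard and Buffoni \cite{BB} treated compact manifolds, and Fathi and Figalli \cite{FF} arbitrary ones. If the source is absolutely continuous and the optimal cost $C(\mu,\nu)$ is finite, there is a unique optimal map, and the mass travels along curves calibrated by a subsolution.

The link with dynamics appears when the marginals are allowed to vary. On a closed manifold, the minimum of $\mu\mapsto C(\mu,\mu)$ is attained by the projections of Mather's minimizing measures, see \cite{BB,mather}. These measures live on the \emph{Aubry set}, the union of the curves calibrated by all subsolutions. The optimal map is then the time-$t$ map of a Lipschitz flow on this set, and one wants to know what this flow typically looks like.

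\emph{Ma\~n\'e's conjecture}, which goes back to \cite{mane} and which we take in the form discussed in \cite{FR,CFR}, predicts the simplest answer. For a residual set of potentials $V\in C^\infty(M)$, the Aubry set of $L+V$ should be a hyperbolic periodic orbit or a hyperbolic fixed point. The problem has two halves: to make the Aubry set hyperbolic, and to turn a hyperbolic Aubry set into a periodic orbit.

Most of what is known concerns the $C^2$ topology. Figalli and Rifford \cite{FR} proved closing lemmas for Aubry sets. Contreras, Figalli and Rifford \cite{CFR} obtained generic hyperbolicity on surfaces. Contreras \cite{contreras-mane,contreras-surf} settled the second half, and with it the $C^2$ conjecture on surfaces. His method comes from his theorem on ground states of Lipschitz functions over expanding maps \cite{contreras}, see also \cite{HLMXZ}. Results in smoother topologies have used the order of a one-dimensional cross-section. This is the case in the work of Massart \cite{massart} on surfaces, of Shi and Xue \cite{SX} on twist maps, and of Gao, Shen and Zhang \cite{GSZ} on expanding circle maps.

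The exponent $2$ is not an accident. Closing an orbit across a gap $\delta$ costs $\delta^2$. A potential which is small in $C^k$, and which singles out a closed curve whose strands are at mutual distance $\delta'$, gains at most $\delta'^k$. For $k=2$ it suffices to make $\delta/\delta'$ small. For large $k$ one needs $\delta\ll\delta'^{k/2}$, and an aperiodic hyperbolic set need not provide such curves.

We prove the second half of the conjecture in the smooth topology, in every dimension.

\begin{theorem}\label{thmdense}{\sl Let $L$ be a $C^\infty$ Tonelli Lagrangian on a closed connected manifold $M$. Let $\mathcal P$ be the set of $V\in C^\infty(M)$ for which the Aubry set of $L+V$ is a single hyperbolic periodic orbit. Then $\mathcal P$ is open. Its closure in the $C^\infty$ topology contains every $V$ for which the Aubry set of $L+V$ contains a non-empty hyperbolic set.}
\end{theorem}

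No bunching or domination is assumed on the hyperbolic set.

\begin{corollary}\label{cor}{\sl {\rm(i)} Ma\~n\'e's conjecture holds for $L$ if and only if the Aubry set of $L+V$ contains a fixed point or a non-empty hyperbolic set for a dense set of $V\in C^\infty(M)$.

{\rm(ii)} Suppose that the critical energy level of $L$ is regular and that the flow on it is Anosov. Then $\mathcal P$ is $C^\infty$-dense in a $C^2$-neighborhood of $0$. This applies to $L=\frac12\|v\|^2-\omega(v)$ when $M$ has negative curvature and $\omega$ is a closed, non-exact $1$-form.}
\end{corollary}

We do not prove the first half of the conjecture, the density of hyperbolicity.

Our proof closes no orbit by hand. We choose the potential at random, and show that a hyperbolic Aubry set is almost surely periodic (Theorem \ref{mainthm}). Statements of this kind were conjectured by Hunt and Ott \cite{HO} in ergodic optimization, and proved by Bochi and Zhang \cite{BZ} for functions on the shift with a very strong modulus of continuity. There are three steps.

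First, concavity in $V$ makes the minimizing measure almost surely stable, and stability forces the frequencies of words in the Aubry set to be rigid. Second, an infinite subshift with rigid frequencies contains long \emph{polygons}. These are cycles obtained by exchanging the pasts and the futures of orbits which share a long word. Third, cyclical monotonicity forces the action of such a polygon to be abnormally small, and this event has probability zero.

The use of concavity in $V$ goes back to Ma\~n\'e \cite{mane}, see also \cite{BC}. Second derivatives of the minimal average action were exploited by Evans and Gomes \cite{EG}. Our proof of zero entropy uses the short cycles of Bressaud and Quas \cite{BQ}, as in \cite{contreras}. Rauzy graphs and bispecial words are classical tools, see \cite{cassaigne}. A twist condition between past and future is also central in \cite{GSZ}.

Section \ref{secback} gathers definitions and known facts. In section \ref{secmain} we state the almost sure theorem and deduce the results above. Section \ref{secstab} contains the first step and section \ref{secpoly} the third. The appendix contains the estimates on convex chains and the second step, which is purely combinatorial.

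\section{Background and some definitions}\label{secback}

From now on $M$ is a closed connected Riemannian manifold of dimension at least two, the case of the circle being immediate. The Lagrangian $L$ is $C^\infty$, superlinear, and has positive definite Hessian in the fibers. We fix an integer $r\ge10$ and take potentials in $C^r(M)$. We write $\|\cdot\|_k$ for the $C^k$ norm, and $C,c$ for positive constants which may change from line to line.

A probability measure $\nu$ on $TM$ with finite first moment is \emph{closed} if $\int d_xf(v)\,d\nu=0$ for all smooth $f$. Closed curves and compactly supported invariant measures give examples. Set $\nu(g)=\int g(x)\,d\nu(x,v)$ and
$$
\beta(V)=\min_{\nu\ \rm closed}\int(L+V)\,d\nu,\qquad \hat V=V-\beta(V).
$$
The function $\beta$ is concave, and $1$-Lipschitz for the uniform norm.

\begin{definition}[\bf Calibration]{\rm A function $\varphi:M\to\R$ is a \emph{subsolution} for $V$ if $\varphi(y)-\varphi(x)\le c_{t,L+\hat V}(x,y)$ for all $x,y$ and $t>0$. A curve $\gamma:\R\to M$ is \emph{calibrated} by $\varphi$ if the action of $L+\hat V$ on each segment of $\gamma$ equals the increment of $\varphi$. The \emph{Aubry set} $\Aub(V)$ is the union of the curves calibrated by every subsolution.}
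\end{definition}

The following facts are classical, see \cite{mather,mane,fathi} and \cite[Sections 2 and 3]{FFR}.

\begin{theorem}\label{classical}{\sl
{\rm(i)} Subsolutions exist, and they are equi-Lipschitz when $V$ stays bounded. A curve calibrated by $\varphi$ is an extremal of $L+\hat V$ with zero energy. It is determined by $\varphi$ and any one of its points.

{\rm(ii)} The set $\Aub(V)$ is compact and non-empty. The velocities of its curves define a Lipschitz vector field on it, whose zeros are fixed points of the Euler--Lagrange flow.

{\rm(iii)} The closed measures realizing $\beta(V)$ are exactly the lifts to $TM$ of the invariant probability measures of this vector field.}
\end{theorem}

We denote by $\phi_t$ the flow on $\Aub(V)$, and identify $\Aub(V)$ with its lift. A \emph{hyperbolic set} is a compact invariant subset of an energy level, without fixed points, which is uniformly hyperbolic for the flow on that level. Invariant sets near a hyperbolic set, for nearby potentials and energies, are again hyperbolic. If $\Aub(V)$ is hyperbolic, there is $\theta<1$ such that, for small $\rho$ and $x,y\in\Aub(V)$,
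\begin{equation}\label{exp}
\max_{|t|\le N}d(\phi_tx,\phi_ty)\le\rho\ \Longrightarrow\ d(\phi_\tau x,y)\le C\theta^N\ \text{ for some }|\tau|\le C\rho .
\end{equation}
For these facts see \cite{FH}.

\medskip
\noindent{\bf Random potentials.} Let $(e_q)_{q\ge1}$ be an orthonormal basis of eigenfunctions of the Laplacian, ordered by eigenvalue. Choose $b$ with $\|e_q\|_r\le Cq^b$, and any $R\ge b+2$. Let $\PP$ be the law of
$$
V=\sum_{q\ge1}q^{-R}\xi_qe_q,
$$
where the $\xi_q$ are independent standard Gaussian variables. The measure $\PP$ is carried by $C^r(M)$ and charges every non-empty open subset. We fix $\bar r\ge r$ so large that
\begin{equation}\label{coef}
|\langle g,e_q\rangle|\le Cq^{-R-b-4}\|g\|_{\bar r}.
\end{equation}

\noindent{\bf Words.} Given a two-sided subshift over a finite alphabet, let $\LL$ be the set of its words, $\LL_N$ those of length $N$, and $p(N)=\#\LL_N$. The \emph{Rauzy graph} $\Gamma_N$ has vertices $\LL_{N-1}$ and edges $\LL_N$, each edge going from its prefix to its suffix. A closed path in $\Gamma_N$ is the same thing as a periodic sequence all of whose factors of length $N$ are in $\LL$. A word is \emph{left-special} if it can be extended to the left by two different letters. \emph{Right-special} words are defined likewise, and a word is \emph{bispecial} if it is both.

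\begin{definition}[\bf Rigid frequencies]{\rm A subshift with an invariant probability measure $\mu$ has \emph{rigid frequencies} if its Rauzy graphs are strongly connected, and if there is an integer $\Lambda\ge2$ with the following property. For all large $\ell$, every $u\in\LL_\ell$ occurs with frequency exactly $\mu[u]$ along every closed path of $\Gamma_{\Lambda\ell}$.}
\end{definition}

\begin{definition}[\bf Polygon]{\rm A \emph{polygon} consists of a word $w$ and of words $u_1,\dots,u_k,v_1,\dots,v_k$ of the same length $m'$, with $k\ge2$. Its \emph{corners} are the words $u_iwv_i$ and $u_{i+1}wv_i$, where $u_{k+1}=u_1$. It is \emph{$m$-separated} if the suffixes of length $m$ of the $u_i$ are pairwise distinct, and so are the prefixes of length $m$ of the $v_i$.}
\end{definition}

\section{The main result}\label{secmain}

\begin{theorem}\label{mainthm}{\sl For $\PP$-almost every $V$ the following holds: if $\Aub(V)$ is hyperbolic, then it is a single periodic orbit.}
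\end{theorem}

The proof is given at the end of section \ref{secpoly}. To deduce Theorem \ref{thmdense}, we need a standard semicontinuity lemma.

\begin{lemma}\label{usc}{\sl Suppose that the flow on $\Aub(V_1)$ is minimal. Then every neighborhood of $\Aub(V_1)$ in $TM$ contains $\Aub(V)$ for all $V$ sufficiently $C^2$-close to $V_1$.}
\end{lemma}

\begin{proof}
Let $V_j\to V_1$, and take curves in $\Aub(V_j)$. Along a subsequence, they converge to an extremal $\gamma$ calibrated by a subsolution $\varphi'$ for $V_1$. Let $\varphi$ be any subsolution for $V_1$. The function $\varphi'-\varphi$ is non-decreasing along $\gamma$. It is constant along the orbits of $\Aub(V_1)$, hence constant on this minimal set.

Both limit sets of $\gamma$ carry an invariant measure, which is minimizing because $\gamma$ is calibrated. So they both meet $\Aub(V_1)$. Therefore $\varphi'-\varphi$ is constant along $\gamma$, and $\varphi$ calibrates $\gamma$. Thus $\gamma$ lies in $\Aub(V_1)$.
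\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdense}]
A hyperbolic periodic orbit persists for nearby potentials and energies, and its continuation is the only complete orbit close to it in its energy level. By Lemma \ref{usc}, having such an orbit as Aubry set is therefore a $C^2$-open condition.

Suppose now that $\Aub(V_0)$ contains a hyperbolic set, and choose a minimal subset $K_0$ of it. Let $W\ge0$ be smooth and vanish exactly on $K_0$, and put $V_1=V_0+\e W$. Then $\beta(V_1)=\beta(V_0)$, and a subsolution for $V_0$ is one for $V_1$. The curves that it calibrates for $V_1$ lie in $\{W=0\}$, so $\Aub(V_1)=K_0$. This set is still hyperbolic if $\e$ is small.

By Lemma \ref{usc}, $\Aub(V)$ is hyperbolic for all $V$ in a $C^r$-neighborhood of $V_1$. Theorem \ref{mainthm} gives potentials arbitrarily $C^r$-close to $V_1$ whose Aubry set is a hyperbolic periodic orbit. By openness they can be taken smooth. Since $r\ge10$ and $\e$ are arbitrary, the theorem follows.
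\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\Aub(V_0)$ contains a fixed point. Add a small non-negative potential which vanishes only there and has positive definite Hessian there. The Aubry set becomes this point. The second variation of the action was non-negative and becomes coercive, so the point is hyperbolic. This situation is open by Lemma \ref{usc}. Together with Theorem \ref{thmdense}, this gives (i).

For (ii), note that $\beta$ is continuous and that the Anosov property is open. In the example, the critical energy is positive because $\omega$ is not exact, and the flow on that level is the geodesic flow.
\end{proof}

\section{Stability and coding of the Aubry set}\label{secstab}

\begin{proposition}\label{stable}{\sl For $\PP$-almost every $V$ there is a unique minimizing measure $\mu$. Moreover, there is a constant $C$ such that, for every closed measure $\nu$ and every $g\in C^{\bar r}(M)$,
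\begin{gather}
|\nu(g)-\mu(g)|\le C\|g\|_{\bar r}\,\Delta(\nu)^{1/2},\quad\text{where }\ \Delta(\nu)=\int(L+\hat V)\,d\nu,\label{Q1}\\
0\le\beta(V)+\mu(g)-\beta(V+g)\le C\|g\|_{\bar r}^2.\label{Q2}
\end{gather}}
\end{proposition}

We call such a potential \emph{stable}.

\begin{proof}
The function $f_q(t)=\beta(V+te_q)$ is concave and $Cq^b$-Lipschitz, so $-f_q''$ is a measure of mass at most $Cq^b$. Put $B_q=\sup_{t>0}|f_q''|([-t,t])/t$. Condition on all the variables except $\xi_q$. The coefficient of $e_q$ has density at most $q^R$, so the Hardy--Littlewood maximal inequality gives $\PP(B_q>B)\le Cq^{R+b}/B$. By the Borel--Cantelli lemma, almost surely $B_q\le Cq^{R+b+2}$ for all $q$, with a random constant. Then
$$
f_q'(0)t-\tfrac12B_qt^2\le f_q(t)-f_q(0)\le\Delta(\nu)+t\nu(e_q)\qquad\text{for all }t.
$$
Hence $|\nu(e_q)-f_q'(0)|^2\le2B_q\Delta(\nu)$. In particular all minimizing measures have the same projection, so they coincide by Theorem \ref{classical}. Summing over $q$ with \eqref{coef} gives \eqref{Q1}.

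The first inequality in \eqref{Q2} follows by testing with $\mu$. The second follows from $\Delta(\nu)+\nu(g)-\mu(g)\ge\Delta(\nu)-C\|g\|_{\bar r}\Delta(\nu)^{1/2}$.
\end{proof}

For the rest of this section $V$ is stable, and $K=\Aub(V)$ is hyperbolic. The flow on $K$ is uniquely ergodic. Put $a=1/(2\bar r+2)$.

\begin{lemma}\label{pseudo}{\sl Let $y_i\in K$ and $t_i>0$, for $i\in\mathbb Z/T\mathbb Z$, satisfy $d(\phi_{t_i}y_i,y_{i+1})\le\delta\le1$. Suppose that the $t_i$ lie in a fixed compact subset of $(0,\infty)$. Then, for every Lipschitz function $g$ on $K$,
$$
\Bigl|\frac1{\sum t_i}\sum_i\int_0^{t_i}g(\phi_ty_i)\,dt-\mu(g)\Bigr|\le C\delta^a\Lip(g).
$$}
\end{lemma}

\begin{proof}
Modify each arc by $O(\delta)$ in the $C^1$ sense, so as to obtain a closed curve. The arcs are calibrated by a Lipschitz function, so the measure $\nu$ of this curve has $\Delta(\nu)\le C\delta$. Extend $g$ to $M$ and mollify it at scale $\eta$. Then \eqref{Q1} gives $|\nu(g)-\mu(g)|\le C\Lip(g)(\eta+\eta^{-\bar r}\delta^{1/2})$. Take $\eta=\delta^a$.
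\end{proof}

\begin{lemma}\label{entropy}{\sl The flow on $K$ has zero topological entropy, and $K$ meets every small transverse disc in a totally disconnected set.}
\end{lemma}

\begin{proof}
We first recall the argument of \cite{BQ}, which shows that in any subshift $\Gamma_N$ has a closed path of length $e^{o(N)}$. Let $h=\lim N^{-1}\log p(N)$. Consider the directed graph with vertices $\LL_N$ and an edge from $w$ to $w'$ when $ww'\in\LL$. It has at least $e^{hkN}$ paths with $k$ vertices. If it has no closed path of length at most $2k$, such a path has distinct vertices and is determined by the set of these vertices. Then $e^{hkN}\le(e\,p(N)/k)^k$, that is $k\le e\,p(N)e^{-hN}=e^{o(N)}$. So this graph has a closed path of length $e^{o(N)}$, and the claim follows.

Apply this to the itineraries of $\phi_1$ for a Borel partition of $K$ into small sets. By \eqref{exp}, a closed path in $\Gamma_{2N+2}$ gives arcs as in Lemma \ref{pseudo}, with $T=e^{o(N)}$ and $\delta=C\theta^N$. Take for $g$ the distance to these arcs. We see that half of the mass of $\mu$ lies within $C\theta^{aN}$ of them.

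The flow is Lipschitz. Hence there is $c>0$ such that, for every $\eta>0$ and all large $N$, this neighborhood is covered by $O(T/\eta)$ sets whose diameter stays below $\eta$ during a time $cN$. By Katok's formula \cite[Theorem 1.1]{katok}, $\mu$ has zero entropy. By the variational principle, so has $K$.

Finally, \eqref{exp} shows that the trace of $K$ on a small transverse disc is covered by $e^{o(N)}$ sets of diameter $C\theta^N$. It has zero box dimension, and is therefore totally disconnected.
\end{proof}

We now construct a section. Fix a small $\tau>0$. Take finitely many small transverse discs $D_i$, from a fixed countable dense family, and compact open subsets $\Sigma_i$ of $K\cap D_i$, such that every orbit segment of length $\tau$ meets some $\Sigma_i$. Replace each $\Sigma_i$ in turn by a compact open subset which avoids $\phi_{[-\tau,\tau]}(\bigcup_{j<i}\Sigma_j)$ and contains the points of $\Sigma_i$ outside $\phi_{(-2\tau,2\tau)}(\bigcup_{j<i}\Sigma_j)$.

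The union $\Sigma$ of these sets has a continuous return time, which is at most $5\tau$. The return map $F$ is bi-Lipschitz. We fix $\tau_1>0$ smaller than all the return times. Then $(x,t)\mapsto\phi_tx$ is bi-Lipschitz on $\Sigma\times[0,\tau_1]$.

Partition $\Sigma$ into compact open sets of small diameter. By hyperbolicity, two points with the same itinerary on $[-N,N]$ are at distance at most $C\theta^N$. Two points whose itineraries differ there are at distance at least $e^{-CN}$. We can thus identify $(\Sigma,F)$ with a uniquely ergodic subshift of zero entropy. We denote its invariant measure by $\mu_\Sigma$.

\begin{proposition}\label{rigid}{\sl The subshift $(\Sigma,\mu_\Sigma)$ has rigid frequencies.}
\end{proposition}

\begin{proof}
Both limit sets of every orbit contain the support of $\mu_\Sigma$, which is transitive. So the Rauzy graphs are strongly connected.

A closed path of length $T$ in $\Gamma_N$ gives points $y_i\in\Sigma$ with $d(Fy_i,y_{i+1})\le C\theta^{N/2}$. Given a Lipschitz function $f$ on $\Sigma$, put $g(\phi_tx)=f(x)\eta(t)$, where $\eta$ is a smooth bump of integral one supported in $(0,\tau_1)$, and put $g=0$ elsewhere. Apply Lemma \ref{pseudo} to the functions $g$ obtained from $f=1$ and from the indicator function of a word $u\in\LL_\ell$. It shows that the frequency of $u$ along the path differs from $\mu_\Sigma[u]$ by at most $Ce^{C\ell}\theta^{aN/2}$. If $N=\Lambda\ell$ with $\Lambda$ large, this is at most $e^{-cN}$ for large $\ell$.

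Along a simple closed path, this frequency is a rational number with denominator at most $p(N)=e^{o(N)}$. Hence it is the same for all simple closed paths. Every closed path decomposes into simple ones, and the weights that $\mu_\Sigma$ gives to the edges of $\Gamma_N$ are a convex combination of those of simple closed paths. So the common value is $\mu_\Sigma[u]$.
\end{proof}

\section{Polygons and their action}\label{secpoly}

We keep the stable potential $V$, its hyperbolic Aubry set $K$, and the section $\Sigma$.

Near a non-zero velocity $v$, the velocities of zero energy form a hypersurface transverse to $v$. Hence, for small positive times, the endpoint of an extremal of zero energy is a local diffeomorphism of its initial velocity and its duration. We may suppose that $\tau$ was chosen small enough for this to apply. Let $(x',y')$ be close to a pair $(x,Fx)$ in the corresponding discs, and let $U$ be a potential close to $\hat V$. There is then a unique extremal of $L+U$ with zero energy, close to the orbit of $x$, going from $x'$ to $y'$. We call it a \emph{step}, and denote its action by $h(x',y';U)$.

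The function $h$ is $C^{r-2}$ in all its variables. It generates the return map, its mixed derivative in $(x',y')$ is invertible, and $D_Uh[g]$ is the integral of $g$ along the step. If $\varphi$ is a subsolution, then
\begin{equation}\label{sub}
h(x',y';\hat V)\ge\varphi(y')-\varphi(x'),\quad\text{with equality for }(x',y')=(x,Fx).
\end{equation}

Let $H_x$ be the Hessian of $\sum_ih(x_i,x_{i+1};\hat V)$ at the orbit $x_i=F^ix$. It is block tridiagonal, and non-negative on $\ell^2$ by \eqref{sub}. Uniform hyperbolicity of an invariant set of a twist map is equivalent to uniform invertibility of these operators \cite{AMB}. Thus $H_x\ge3c_1$ for some $c_1>0$. Put $G_x=H_x^{-1}$.

The inverse $G$ of any uniformly positive block tridiagonal matrix satisfies
\begin{equation}\label{cocycle}
G(t,s)=A_{t-1}\cdots A_s\,G(s,s)\quad(t\ge s),\qquad A_i=G(i+1,i)G(i,i)^{-1}.
\end{equation}
For $G=G_x$ the matrices $A_i$ form a continuous invertible cocycle over $F$, whose products we write $A^{(N)}(x)$. Let $-\chi$ be its top Lyapunov exponent. We have $0<\chi<\infty$, by Lemma \ref{chain}(i). By unique ergodicity \cite{furman},
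\begin{equation}\label{upper}
\|A^{(N)}(x)\|\le Ce^{-\chi'N}\quad\text{on $\Sigma$, for each }\chi'<\chi,\text{ with }C=C(\chi').
\end{equation}

\subsection{Models}

We fix three small radii $\varrho'\ll\varrho_1\ll\varrho$. We take the partition of $\Sigma$ so fine that the piece with label $\mathsf a$ lies within $\varrho'$ of a point $o_{\mathsf a}$ of its disc, which we call its \emph{center}. Given $N_0$, put $\NN=\LL_{N_0}$, and call a word \emph{admissible} if all its factors of length $N_0$ belong to $\NN$.

To an admissible word $W$ we attach the function $\sum_ih(x_i,x_{i+1};U)$, where $x_i$ ranges over the ball of radius $\varrho$ about the center of the letter $W_i$. Suppose that one end variable is frozen within $\varrho'$ of its center, and that we minimize over the interior variables. We obtain a function of the other end variable, defined on a ball of radius $\varrho_1$, which we call an \emph{end potential}.

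A \emph{chain along $W$} is the sum $\sum_ih(x_i,x_{i+1};U)$ in which each end is treated in one of two ways. Either it is frozen within $\varrho'$ of its center. Or it is free, and carries a convex combination of end potentials of words that prolong $W$ admissibly. In the second case all the variables are restricted to the balls of radius $\varrho_1$.

\begin{lemma}\label{model}{\sl The radii can be chosen so that the following holds. For every $\e>0$ there are $N_0$, a ball $\OO\subset C^r(M)$ containing $\hat V$, and $\chi'\in[\chi-\e,\chi)$, with $\log\#\NN\le\e N_0$ and with these properties. For every $U$ in the doubled ball $2\OO$, all chains along admissible words of length at least $N_0$ are convex chains in the sense of appendix \ref{appchain}, with uniform constants. They have interior minimizers, at which
\begin{equation}\label{green}
\|G(s,t)\|\le Ce^{-\chi'|s-t|}.
\end{equation}}
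\end{lemma}

\begin{proof}
Fix a large $N_1$, and take $N_0\ge N_1$. On each window of length $N_1$, the Hessian of $\sum h$ has entries within $O(\varrho+\|U-\hat V\|_r)$ of those of some $H_x$. Localizing with a partition of unity of slope $O(1/N_1)$, we find that the Hessian is at least $c_1$, provided $\varrho$ and $\OO$ are small. At the centers, the gradient is $O(\varrho'+\|U-\hat V\|_r)$.

By Lemma \ref{chain}, the end potentials are well defined if $\varrho_1\ll\varrho$, and their derivatives involving the end variable are uniformly bounded. With end potentials, the Hessian is a Schur complement of the Hessian of a longer chain. So it is still at least $c_1$, and this bound passes to convex combinations. Lemma \ref{chain} gives interior minimizers if $\varrho'\ll\varrho_1$ and $\OO$ is small.

Fix $\chi'$. By \eqref{upper}, applied with a slightly larger exponent, there is $N_2$ with $\|A^{(N_2)}\|<e^{-\chi'N_2}$ on $\Sigma$. Consider the minimizer of a chain, in the middle of a window of length $N_0$. By \eqref{dx}, it is exponentially close in $N_0$ to an orbit of $\Sigma$, up to an error $O(\|U-\hat V\|_r)$. By Lemma \ref{chain}(i) and the resolvent identity, its matrices $A_i$ are then as close as we wish to those of that orbit, if $N_0$ is large and $\OO$ is small. So their products over $N_2$ consecutive steps have norm at most $e^{-\chi'N_2}$, except within distance $N_0$ of the ends. With \eqref{cocycle}, this gives \eqref{green}. The bound on $\#\NN$ holds for large $N_0$ because the entropy is zero.
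\end{proof}

We call \emph{model} the data consisting of the discs, centers and radii, the open sets that single out the steps, the set $\NN$, the ball $\OO$ and the number $\chi'$, subject to the conclusions of Lemma \ref{model} about chains. These conclusions do not refer to $V$. All the data can be taken in fixed countable families, so we need only consider countably many models.

\subsection{The action of a polygon}

Fix a model, and a polygon with admissible corners, at most $k_0$ words $u_i$, and $N_0\le m'\le\ell$, where $|w|=\ell+1$. We place $w$ at the sites $0,\dots,\ell$. The step $s$ joins the sites $s$ and $s+1$. Let $\EE(W;U)$ be the minimum of the chain along $W$ with both ends frozen at their centers. The \emph{action} of the polygon is
$$
\Phi(U)=\sum_{i=1}^k\bigl[\EE(u_iwv_i;U)-\EE(u_{i+1}wv_i;U)\bigr].
$$
Its natural size is $S=e^{-\chi'\ell}$.

We shall use the following remark several times. An alternating sum $\sum_i[X(u_i,v_i)-X(u_{i+1},v_i)]$ can be written in three ways: as a sum of $k$ differences in $u$, of $k$ differences in $v$, or of $k$ mixed second differences. Suppose that $X$ is $\EE$ or one of its derivatives. A difference between $u$ and $u'$ is then the integral of a derivative with respect to $\lambda\in[0,1]$, where the left end carries $1-\lambda$ times the end potential of $u$ plus $\lambda$ times that of $u'$. The parameter $\lambda$ is located at the site $0$. In the same way, a difference in $v$ produces a parameter located at the site $\ell$.

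\begin{lemma}\label{size}{\sl On $2\OO$, the first three derivatives of $\Phi$ have norm at most $C\ell^CS$. If the model is the one given by Lemma \ref{model} for $V$, and all the corners belong to the language of $\Sigma$, then
$$
|\Phi(\hat V)|\le C\ell^CSe^{-\chi'm'}.
$$}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{chain}(iv), applied to the mixed second differences.

For the second, choose an orbit segment of $\Sigma$ with itinerary $u_iwv_i$, and let $x_i,y_i$ be its endpoints. Write $\EE_W(x,y)$ for the minimum with the ends frozen at $x$ and $y$, for the potential $\hat V$. The orbit segment is a critical point of its chain, hence the minimizer. By \eqref{sub},
$$
\sum_i\bigl[\EE_{u_iwv_i}(x_i,y_i)-\EE_{u_{i+1}wv_i}(x_{i+1},y_i)\bigr]\le\sum_i\bigl[\varphi(x_{i+1})-\varphi(x_i)\bigr]=0.
$$
Move $x_i$ to its center. It appears in two terms with opposite signs, so the sum changes by a mixed difference between a parameter at the site $-m'$ and one at the site $\ell$. This change is at most $C\ell^Ce^{-\chi'(\ell+m')}$. The same holds for the $y_i$. This bounds $\Phi(\hat V)$ from above. Starting from orbits with itineraries $u_{i+1}wv_i$ bounds it from below.
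\end{proof}

We next show that such a small value is almost never compatible with a large second derivative of both signs. The signs matter because $V\mapsto\hat V$ is not known to be smooth. For a stable potential $V$ with minimizing measure $\mu$, define the quadratic form
$$
Q(g)=D^2\Phi(\hat V)\bigl[g-\mu(g),\,g-\mu(g)\bigr].
$$

\begin{proposition}\label{rare}{\sl There is $\kappa_0>0$, depending only on $\PP$, with the following property. Fix a model, an integer $k_0$ and a rational $\sigma>0$. Put $\kappa=\kappa_0\chi'$, and suppose that $(2k_0+1)\log\#\NN\le\kappa\sigma N_0$. Then, for almost every $V$ with $\hat V\in\OO$, only finitely many polygons with admissible corners, $k\le k_0$ and $\sigma\ell\le m'\le\ell$ satisfy both of these conditions:
\begin{itemize}
\item[\rm(a)] $|\Phi(\hat V)|\le Se^{-\chi'm'/2}$;
\item[\rm(b)] on the unit ball of $C^{\bar r}(M)$, the form $Q$ takes a value larger than $Se^{-\kappa m'}$ and a value smaller than $-Se^{-\kappa m'}$.
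\end{itemize}}
\end{proposition}

\begin{proof}
Fix a polygon with $\ell$ large, and put $P=\lceil e^{2\kappa m'}\rceil$ and $\delta=e^{-\chi'm'/6}$. Let $Y$ be the Borel set of stable potentials such that $\hat V\in\OO$, conditions (a) and (b) hold, the constant in \eqref{Q2} is at most $P$, and $|\xi_q|\le P$ for $q\le P$. Almost every $V$ satisfies the last two conditions for all large $P$.

Freeze the $\xi_q$ with $q>P$. Tile the space $\R^P$ of the other coordinates by cubes of side $\delta$, and consider a cube containing a point $V\in Y$. Its other points are the potentials $V+g$, where $\|g\|_r\le C\delta$ and $\|g\|_{\bar r}$ is at most $\delta$ times a fixed power of $P$. By \eqref{Q2},
$$
\widehat{V+g}=\hat V+\bigl(g-\mu(g)\bigr)+\omega(g),\qquad0\le\omega(g)\le P^{b'}\delta^2,
$$
where $\omega$ is a convex real function and $b'$ depends only on $\PP$. We take $\kappa_0$ so small that $P^{b'+2}\delta\le1$. Taylor's formula and Lemma \ref{size} give
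\begin{equation}\label{taylor}
\Phi(\widehat{V+g})=\text{(affine in $g$)}+\tfrac12Q(g)+D\Phi(\hat V)[1]\,\omega(g)+O(\ell^CSP^{b'}\delta^3).
\end{equation}

Suppose that $D\Phi(\hat V)[1]\ge0$; the other case is symmetric. Take a function in the unit ball of $C^{\bar r}(M)$ at which $Q>Se^{-\kappa m'}$, and truncate its expansion at the index $P$. By \eqref{coef} and Lemma \ref{size}, this changes $Q$ by $O(\ell^CS/P)$. We obtain a direction $g_*=\sum_{q\le P}q^{-R}\eta_qe_q$ with
$$
\sum_q|\eta_q|\le C,\qquad Q(g_*)\ge\tfrac12Se^{-\kappa m'}.
$$
Along each line parallel to $g_*$, the sum of the first three terms in \eqref{taylor} has second derivative at least $\frac12Se^{-\kappa m'}$, because $\omega$ is convex. Now (a) reads $|\Phi|\le S\delta^3$. It can therefore hold on such a line only for a set of parameters of length at most $C(\ell^CP^{b'}\delta^3e^{\kappa m'})^{1/2}$.

The flux of the vector $(\eta_q)$ into the cube is at most $C\delta^{P-1}$. So $Y$ occupies a fraction of the cube which is at most
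$$
C(\ell^CP^{b'}\delta\,e^{\kappa m'})^{1/2}\le e^{-2\kappa m'},
$$
if $\kappa_0$ is small enough and $\ell$ is large. The Gaussian density varies on the cube by a factor at most $e^{CP^2\delta}\le C$. Hence $\PP(Y)\le Ce^{-2\kappa m'}$.

For given $\ell$ and $m'$, the hypothesis on $\NN$ bounds the number of polygons by $Ce^{\kappa\sigma\ell}\le Ce^{\kappa m'}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\subsection{Periodicity}

We return to our potential $V$ and its Aubry set $K$. We need enough potentials to act on a single step.

\begin{lemma}\label{span}{\sl There is a finite set $\Psi\subset C^\infty(M)$ with the following properties. The support of each $\psi\in\Psi$ meets $K$ only in $\phi_{(0,\tau_1)}\Sigma$. At every pair $(x,Fx)$, the gradients in $(x',y')$ of the functions $D_Uh[\psi]$, $\psi\in\Psi$, span the whole space.}
\end{lemma}

\begin{proof}
Fix $x$, and let $\gamma$ be its step. Let $J$ be the Jacobi field along $\gamma$ produced by a non-zero displacement of the two endpoints in their discs. It cannot be tangent to $\gamma$ on an interval. Indeed, since the energy is fixed, it would then be a constant multiple of $\dot\gamma$, whereas the discs are transverse.

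So there is a $C^2$ function $\psi$, supported near $\phi_{\tau_1/2}x$ and vanishing on $\gamma$, with $\int d\psi(J)\,dt\ne0$. This integral is the derivative of $D_Uh[\psi]$ in the direction of the displacement. Approximating by smooth functions, we get a finite spanning set at $x$. We conclude by compactness of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $V$ be stable, and suppose that it satisfies the conclusion of Proposition \ref{rare} for each of the countably many choices of a model, of $k_0$ and of $\sigma$. Almost every potential does so. Suppose that $K=\Aub(V)$ is hyperbolic. If $\Sigma$ is finite, then $K$ is a single periodic orbit, by unique ergodicity. We assume that $\Sigma$ is infinite, and derive a contradiction.

\emph{Step 1: choice of a polygon.} Let $\Lambda$ be given by Proposition \ref{rigid}. Fix a large integer $D$, depending only on $V$, $\PP$ and the coding. Theorem \ref{polygons} associates with $D$ two constants $\sigma$ and $k_0$, and we may take $\sigma$ rational. Choose $\e\le\sigma\chi/8$ so small that the model of Lemma \ref{model} has $\chi'\ge\chi/2$ and satisfies the hypothesis of Proposition \ref{rare}.

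Let $\mathcal G_N$ be the set of itineraries of length $N$ of the points $x$ with $\|A^{(N)}(x)\|\ge e^{-(\chi+\e)N}$. By Kingman's theorem, $\mu_\Sigma(\mathcal G_N)\to1$. Theorem \ref{polygons} gives arbitrarily large $N$, and $m$-separated polygons with corners in the language of $\Sigma$, such that
$$
k\le k_0,\qquad m\ge\sigma N,\qquad m'=Dm\le\ell<N,
$$
and such that $w$ is a factor of a word of $\mathcal G_N$. By Lemma \ref{size}, these polygons satisfy condition (a) of Proposition \ref{rare} when $N$ is large. We shall show that they also satisfy (b), which is the desired contradiction.

\emph{Step 2: two perturbations.} Put $j=(\Lambda+1)m$. Let $\alpha$ be the factor of $u_1w$ on the sites $[-m,j]$, and $\alpha'$ the factor of $wv_1$ on the sites $[\ell-j,\ell+m]$. Let $\Sigma'$ be the set of points of $\Sigma$ whose itinerary has $\alpha$ ending at time $0$.

The sets $\phi_{[0,\tau_1]}\Sigma'$ and $\phi_{[0,\tau_1]}(\Sigma\setminus\Sigma')$ are at distance at least $e^{-Cm}$. Choose a smooth function $0\le\zeta_1\le1$ equal to $1$ near the first and to $0$ near the second, on neighborhoods of width $e^{-Cm}$, with $\|\zeta_1\|_{\bar r}\le e^{Cm}$. Define $\zeta_2$ in the same way, from the itineraries in which $\alpha'$ begins at time $0$. Put
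$$
g_1=\zeta_1\psi_1,\qquad g_2=\zeta_2\psi_2,
$$
where $\psi_1,\psi_2\in\Psi$ will be chosen later. Then $\|g_i\|_{\bar r}\le e^{C_2m}$, with $C_2$ independent of $D$, and $|\mu(g_i)|\le C$.

Call a step $s$ \emph{inner} if $-m'/2\le s\le\ell+m'/2$. Consider the minimizer defining $\EE(W;\hat V)$, for a corner $W$. By \eqref{dx}, its inner steps are within $C\theta^{m'/2}$ of an orbit of $K$ with itinerary $W$, where we increase $\theta<1$ if necessary. Since $D$ is large, we obtain the following description. Near an inner step $s$, the function $g_1$ equals $\psi_1$ if $\alpha$ ends at the site $s$ in $W$, and it vanishes otherwise. Likewise $g_2$ equals $\psi_2$ if $\alpha'$ begins at the site $s$, and it vanishes otherwise.

We note that $\alpha$ cannot end at a site $s$ of a corner with $0<|s-j|<m$. Otherwise the prefix of $w$ of length $\Lambda m$ would occur twice at distance less than $m$, contrary to Lemma \ref{growth}(a). For the same reason, $\alpha'$ cannot begin at a site $s$ with $0<|s-(\ell-j)|<m$.

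\emph{Step 3: only one term matters.} Let $f,f'\in\{g_1,g_2,1\}$. By the chain rule, $D^2\Phi(\hat V)[f,f']$ is a sum of $O(\ell^2)$ terms, indexed by pairs of steps $(s,t)$. The term $(s,t)$ is the alternating sum, over the corners, of the mixed derivative of $\EE$ obtained by adding $f$ to the potential at the step $s$ only, and $f'$ at the step $t$ only. We call $(f,s)$ and $(f',t)$ its \emph{factors}. At inner steps, we replace $g_i$ by $\psi_i$ or by $0$, according to Step 2.

Say that a factor $(f,s)$ is \emph{on the left} if $s<0$, or if $f=g_1$ and $s<j+m$. Say that it is \emph{on the right} if $s\ge\ell$, or if $f=g_2$ and $s>\ell-j-m$. No factor is on both sides, because $D$ is large. A factor which is not on the left does not depend on the word $u_i$ of the corner, and one which is not on the right does not depend on $v_i$.

If no factor is on the left, we write the term as a sum of differences in $u$, which introduces a parameter located at $0$. If no factor is on the right, we take differences in $v$ in the same way, and if neither side has a factor we take mixed differences. In all cases, Lemma \ref{chain}(iv) bounds a term with inner steps by
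$$
C\ell^Ce^{-\chi'(s_+-s_-)}.
$$
Here $s_-$ is the position of a factor on the left, or $0$ if there is none. Similarly $s_+$ is the position of a factor on the right, or $\ell$ if there is none.

By Step 2, a non-zero term has $s_-\le j$, and even $s_-\le j-m$ unless $(g_1,j)$ is one of its factors. It also has $s_+\ge\ell-j$, and even $s_+\ge\ell-j+m$ unless $(g_2,\ell-j)$ is one of its factors. If some step is not inner, the bound must be multiplied by $e^{2C_2m}$, but then $s_+-s_-\ge\ell-j+m'/2-1$. Since $D$ is large, every term except the one with factors $(g_1,j)$ and $(g_2,\ell-j)$ is at most
$$
\mathsf E=C\ell^Ce^{-\chi'(\ell-2j+m)}.
$$
Let $X$ be this exceptional term. Increasing the constants in $\mathsf E$, and denoting also by $Q$ the associated bilinear form, we have
\begin{equation}\label{three}
|Q(g_1)|+|Q(g_2)|+|Q(g_1,g_2)-X|\le\mathsf E .
\end{equation}

\emph{Step 4: the exceptional term.} The polygon is $m$-separated, so only the corner $u_1wv_1$ contributes to $X$. Let $G$ be the inverse Hessian of its chain. By \eqref{second}, $-X$ is obtained by evaluating $G$ on the gradient of $D_Uh[\psi_1]$ at the step $j$ and the gradient of $D_Uh[\psi_2]$ at the step $\ell-j$. By Lemma \ref{span}, we can choose $\psi_1$ and $\psi_2$ so that
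$$
|X|\ge c\,\|G(j,\ell-j)\|.
$$

Since $w$ is a factor of a word of $\mathcal G_N$, it is the itinerary of a point $x$ for which, by \eqref{cocycle}, \eqref{upper} and submultiplicativity of the norm,
$$
\|G_x(j,\ell-j)\|\ge c\,e^{-\chi'(\ell-2j)-2\e N}\ge c\,e^{-\chi'(\ell-2j+m/2)}.
$$
On the sites of $w$, the matrix $G$ is the inverse Hessian of a chain along $w$ with end potentials. The matrix $G_x$ is a limit of such inverse Hessians, with other end potentials. Their entries are second derivatives of the minimum with respect to linear forces. Interpolating between the end potentials, and using Lemma \ref{chain}(iv), we get
$$
\|G(j,\ell-j)-G_x(j,\ell-j)\|\le C\ell^Ce^{-\chi'(\ell-j)}.
$$
Recall that $m\ge\sigma\ell$. For large $N$ we thus have $|X|\ge c\,e^{-\chi'(\ell-2j+m/2)}$, which is larger than $2\mathsf E$ and than $S$.

By \eqref{three}, the numbers $Q(g_1+g_2)$ and $Q(g_1-g_2)$ have opposite signs, and their absolute values are at least $S$. Moreover $\|g_1\pm g_2\|_{\bar r}^2\le4e^{2C_2m}$. This is smaller than $e^{\kappa m'}$ as soon as $\kappa_0\chi D/2>2C_2$ and $N$ is large. So condition (b) holds, and the proof is complete.
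\end{proof}

\bigskip
\appendix
\centerline{\Large\bf Appendix}

\section{Convex chains}\label{appchain}

\begin{definition}{\rm A \emph{convex chain} is a function
$$
E(x,\tau)=\sum_{i=0}^{N-1}h_i(x_i,x_{i+1},\tau)
$$
of variables $x_i$ in a Euclidean ball of radius $\varrho$ about $0$, and of a parameter $\tau$ in a Banach space, with the following properties. The derivatives of the $h_i$ of order at most $6$ which involve some variable $x_i$ are bounded by $C_1$. The Hessian $D_x^2E$ is at least $c_1>0$. Finally, $|\partial_{x_i}E(0,\tau)|\le\varrho'$ for all free variables $x_i$.

Either end variable may be frozen, and is then counted among the parameters. A parameter is \emph{located at $s$} if it enters only in $h_s$. We write $G=(D_x^2E)^{-1}$ and $\EE(\tau)=\min_xE(x,\tau)$.}
\end{definition}

\begin{lemma}\label{chain}{\sl There are $C$ and $\theta<1$, depending only on $C_1$ and $c_1$, such that:
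\begin{itemize}
\item[\rm(i)] $\|G(s,t)\|\le C\theta^{|s-t|}$.
\item[\rm(ii)] If $C\varrho'<\varrho$, the minimum is attained at the unique critical point, and this point satisfies $|x_i|\le C\varrho'$ for all $i$.
\item[\rm(iii)] In that case, the derivatives of $\EE$ of order at most $6$ which involve a frozen end variable are bounded by $C$.
\item[\rm(iv)] Suppose moreover that $\|G(s,t)\|\le C_0e^{-\chi'|s-t|}$ at the minimizer. Consider a derivative of $\EE$ of order at most $6$, in unit directions, which involves parameters located at $s$ and at $t$, with $|s-t|\ge2$. It is bounded by $C'N^6e^{-\chi'|s-t|}$, where $C'$ depends only on $C_0$, $C_1$ and $\chi'$.
\end{itemize}}
\end{lemma}

\begin{proof}
The Hessian $H$ is block tridiagonal and satisfies $c_1\le H\le C_3$. Thus $G=C_3^{-1}\sum_k(1-H/C_3)^k$, and the term of index $k$ has no entry with $|s-t|>k$. This gives (i), also for chains indexed by $\mathbb Z$. In particular, $G$ is bounded on $\ell^\infty$.

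Solve $\nabla E(x)=(1-\lambda)\nabla E(0)$ by continuation from $\lambda=0$ to $\lambda=1$. Since $\dot x=-G\nabla E(0)$, we get a critical point with $|x_i|\le C\varrho'$. Strict convexity gives the rest of (ii).

At the minimizer we have $\partial_\tau\EE=\partial_\tau E$, and
\begin{gather}
\partial_\tau x=-G\,\partial_x\partial_\tau E,\label{dx}\\
\partial_\tau\partial_{\tau'}\EE=\partial_\tau\partial_{\tau'}E-\langle\partial_x\partial_\tau E,\,G\,\partial_x\partial_{\tau'}E\rangle.\label{second}
\end{gather}
By \eqref{dx} and (i), the influence of a frozen end value on $x_i$ decays exponentially with the distance from $i$ to that end.

We also have $\partial G=-G(\partial H)G$. By induction, a derivative of $\EE$ of order $k$ is a finite sum of terms indexed by trees with at most $2k$ vertices. Each vertex carries a derivative of order at most $k$ of some $h_i$, and is summed over its position $i$. Each edge carries an entry of $G$ between the positions of its ends, up to a shift by one. Each of the $k$ parameters is attached to a vertex, and a parameter located at $s$ fixes the position of its vertex.

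If one position is fixed, the sum over the others converges uniformly in $N$ by (i). This proves (iii). For (iv), the tree contains a path joining the positions $s$ and $t$, and the product of the entries of $G$ along this path is at most $C'e^{-\chi'|s-t|}$. The path has at most $k-2$ interior vertices, since each of them carries a parameter or a branch. Summing over their positions gives a factor at most $N^6$, and the sums over the remaining vertices converge.
\end{proof}

\section{Subshifts with rigid frequencies}

In this appendix $(\Sigma,\mu)$ is an infinite subshift with rigid frequencies and constant $\Lambda$. The function $p$ is then strictly increasing, and there are right-special words of every length. Each word lies on a closed path of every larger Rauzy graph, so $\mu[u]>0$ for all $u\in\LL$. Consequently, for large $\ell$, every closed path of $\Gamma_N$ with $N\ge\Lambda\ell$ contains all the words of length $\ell$.

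Let $Z_N$ be the space of functions $z:\LL_N\to\R$ of total sum zero which satisfy $\sum_{\mathsf a}z(\mathsf aw)=\sum_{\mathsf b}z(w\mathsf b)$ for all $w\in\LL_{N-1}$. Such a function extends to shorter words by taking marginals, and this defines maps $Z_{N+1}\to Z_N$. Since $\Gamma_N$ is strongly connected, its cycle space is spanned by closed paths. Therefore
\begin{equation}\label{Z}
\dim Z_N=p(N)-p(N-1),\qquad z=0\text{ on }\LL_\ell\ \text{ if }z\in Z_N,\ N\ge\Lambda\ell,
\end{equation}
the second assertion being valid for large $\ell$.

\begin{lemma}\label{growth}{\sl For all large $\ell$:
\begin{itemize}
\item[\rm(a)] Along a path of $\Gamma_{\Lambda\ell+1}$, two occurrences of a word of length $\Lambda\ell$ are at distance at least $p(\ell)>\ell$.
\item[\rm(b)] $\mu[w]\le1/p(\ell)$ if $|w|\ge\Lambda\ell$, and $\mu[w]\ge1/p(\Lambda\ell)$ if $|w|\le\ell$.
\item[\rm(c)] $p(2\Lambda^2\ell)\ge2p(\ell)$.
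\item[\rm(d)] $p(p(\ell))\le p(\ell)^{4\Lambda^2}$.
\end{itemize}}
\end{lemma}

\begin{proof}
Two occurrences bound a closed path, which contains all the words of length $\ell$. This gives (a) and the first half of (b). The second half follows by computing the frequency along a simple closed path of $\Gamma_{\Lambda\ell}$.

Put $N=2\Lambda^2\ell\ge\Lambda(\Lambda\ell+1)$. A simple closed path of $\Gamma_N$ has length at most $p(N)$. It contains two different extensions of a right-special word of length $\Lambda\ell$, so it contains that word twice. Now (a) gives (c).

For (d), we claim that $p(p(\ell))\le p(N)^2$. This is clear if $p(\ell)\le N$. Otherwise, consider two words of length $p(\ell)$ with the same first $N$ letters and the same last $N$ letters. The difference of the corresponding paths in $\Gamma_N$ belongs to $Z_N$. By \eqref{Z}, the two words have the same factors of length $\Lambda\ell+1$. By (a), neither of them repeats a factor of length $\Lambda\ell$. So they are equal, and the claim follows. Finally, $p(N)\le p(\ell)^{2\Lambda^2}$ by submultiplicativity.
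\end{proof}

\begin{theorem}\label{polygons}{\sl For every integer $D\ge2$ there are $\sigma>0$ and $k_0$ with the following property. Let $\mathcal G_N\subset\LL_N$ be sets with $\mu(\mathcal G_N)\to1$. Then there are arbitrarily large $N$, and $m$-separated polygons with corners in $\LL$, such that
$$
k\le k_0,\qquad m\ge\sigma N,\qquad m'=Dm<|w|,
$$
and such that $w$ is a factor of a word of $\mathcal G_N$.}
\end{theorem}

\begin{proof}
In this proof, the constants depend only on $\Lambda$ and on the alphabet, until $D$ enters in Step 4.

\emph{Step 1: a good scale.} By Lemma \ref{growth}(d), $p$ has polynomial growth along a subsequence. Hence there are a constant $B$ and arbitrarily large integers $\ell'$ with $p(20\Lambda^5\ell')\le Bp(\ell')$. We take $B$ to be an integer, and put
$$
\ell=\Lambda\ell',\qquad N=20\Lambda^3\ell,\qquad P=p(\ell').
$$
By Lemma \ref{growth}(b),
\begin{equation}\label{freq}
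\frac1{BP}\le\mu[w]\le\frac1P\qquad\text{if }\ell\le|w|\le N.
\end{equation}
So a word of length at least $\ell$ has at most $B$ left extensions of any given length at most $N$. The tree of these extensions thus has fewer than $B$ branching nodes. The same holds on the right.

\emph{Step 2: there are few bispecial words.} Let $\mathcal B$ be the set of bispecial words with length in $[3\ell,9\Lambda^3\ell]$. Cut a word of length $N$ into $20\Lambda^3$ blocks of length $\ell$. An occurrence of an element of $\mathcal B$ contains a whole block. Its two ends then correspond to branching nodes in the two extension trees of that block. So there are at most $20\Lambda^3B^2$ such occurrences.

We take the expectation of the number of occurrences of the elements of a subset $\mathcal B'\subset\mathcal B$, and use \eqref{freq}. This gives
$$
\#\mathcal B'\le C\,\frac P\ell\ \mu\bigl(\{W\in\LL_N\mid W\text{ contains an element of }\mathcal B'\}\bigr).
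$$
In particular $\#\mathcal B\le CP/\ell$. Call an element of $\mathcal B$ \emph{bad} if it is not a factor of any word of $\mathcal G_N$. The number of bad words is $o(P/\ell)$.

\emph{Step 3: a cycle which survives for a long time.} To lift $z\in Z_i$ to $Z_{i+1}$, we must find, for each $w\in\LL_{i-1}$, numbers $z(\mathsf aw\mathsf b)$ with row sums $z(\mathsf aw)$ and column sums $z(w\mathsf b)$. This is always possible if $w$ is not bispecial. If $w$ is bispecial, it is possible when all these sums vanish. So the image of $Z_{i+1}$ in $Z_i$ has codimension at most a constant times the number of bispecial words of length $i-1$.

Let $q=\lfloor c_0\ell\rfloor$ with $0<c_0\le1$, and let $I$ be the set of integers in $(4\Lambda\ell,8\Lambda^3\ell]$. By \eqref{Z} and Lemma \ref{growth}(c), we have $\sum_{i\in I}\dim Z_i\ge P$. The sum over $i\in I$ of the codimensions of the images of $Z_{i+q}$ in $Z_i$ is at most $Cq\,\#\mathcal B$. This is at most $P/2$ if $c_0$ is small. Hence, for some $i\in I$, the image of $Z_{i+q}$ in $Z_i$ has dimension at least $cP/\ell$.

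Impose the conditions $z(\mathsf aw\mathsf b)=0$, for all letters $\mathsf a,\mathsf b$ and all bad words $w$ with $|w|+2\le i$. There are $o(P/\ell)$ of them. For large $\ell$, we can therefore find $z\in Z_{i+q}$ which satisfies them and does not vanish identically on $\LL_i$.

Let $\mathsf aw_0\mathsf b$ be a shortest word on which $z$ is not zero. Its length is at most $i$, and it exceeds $4\ell$ by \eqref{Z}. Since $z$ vanishes on all shorter words, $w_0$ is bispecial. Thus $w_0\in\mathcal B$, and $w_0$ is not bad.

\emph{Step 4: localization.} Choose a factor $w_*$ of $w_0$ of length $\ell$, at distance at least $\ell$ from both ends of $w_0$. Call an integer $x\in[0,\ell]$ \emph{marked} in either of two cases: some left-special word ends with $w_*$ and begins $x$ sites before $w_0$, or some right-special word begins with $w_*$ and ends $x$ sites after $w_0$. By Step 1, fewer than $2B$ integers are marked.

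Put $d_0=\lfloor(2D)^{-2B}q\rfloor$, and consider the $2B$ disjoint intervals $[d,2Dd)$, where $d=(2D)^\nu d_0$ and $0\le\nu<2B$. One of them contains no marked integer. For this $d$, let $w$ be the word $w_0$ with $d$ letters removed at each end, and put $m=2d$ and $m'=Dm$. Then $m'\le q\le\ell<|w|$. Also $m\ge\sigma N$, for a constant $\sigma>0$ depending on $D$.

Consider the matrix $z(uwv)$, indexed by words $u,v$ of length $m$, with entry $0$ if $uwv\notin\LL$. It is well defined, because $|uwv|=|w_0|+2d\le i+q$. Its row and column sums vanish, because $|uw|=|wv|=|w_0|$. It is not zero, because $z(\mathsf aw_0\mathsf b)\ne0$. Its support is therefore a non-empty bipartite graph in which every vertex has degree at least two. This graph contains a simple cycle $u_1,v_1,\dots,u_k,v_k$, and $2\le k\le B$ by Step 1.

No integer of $[d,2Dd)$ is marked. Hence each word $u_iw$ has a unique extension to the left by $m'-m$ letters, and each $wv_i$ has a unique extension to the right by as many letters. Replace $u_i$ and $v_i$ by the corresponding words of length $m'$. Every word of $\LL$ can be extended on both sides, so the corners remain in $\LL$. The resulting polygon has all the required properties, with $k_0=B$.
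\end{proof}

\begin{thebibliography}{99}

\bibitem{AMB} {\sc S. Aubry, R.S. MacKay \& C. Baesens:} {\em Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models.} Physica D, {\bf 56} (1992), 123--134.

\bibitem{BB} {\sc P. Bernard \& B. Buffoni:} {\em Optimal mass transportation and Mather theory.} J. Eur. Math. Soc., {\bf 9} (2007), 85--121.

\bibitem{BC} {\sc P. Bernard \& G. Contreras:} {\em A generic property of families of Lagrangian systems.} Ann. of Math., {\bf 167} (2008), 1099--1108.

\bibitem{BZ} {\sc J. Bochi \& Y. Zhang:} {\em Ergodic optimization of prevalent super-continuous functions.} Int. Math. Res. Not. (2016), 5988--6017.

\bibitem{brenier} {\sc Y. Brenier:} {\em Polar factorization and monotone rearrangement of vector-valued functions.} Comm. Pure Appl. Math., {\bf 44} (1991), 375--417.

\bibitem{BQ} {\sc X. Bressaud \& A. Quas:} {\em Rate of approximation of minimizing measures.} Nonlinearity, {\bf 20} (2007), 845--853.

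\bibitem{cassaigne} {\sc J. Cassaigne:} {\em Complexit\'e et facteurs sp\'eciaux.} Bull. Belg. Math. Soc., {\bf 4} (1997), 67--88.

\bibitem{contreras} {\sc G. Contreras:} {\em Ground states are generically a periodic orbit.} Invent. Math., {\bf 205} (2016), 383--412.

\bibitem{contreras-mane} {\sc G. Contreras:} {\em Generic Ma\~n\'e sets.} arXiv:1410.7141.

\bibitem{contreras-surf} {\sc G. Contreras:} {\em Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces.} Preprint (2024).

\bibitem{CFR} {\sc G. Contreras, A. Figalli \& L. Rifford:} {\em Generic hyperbolicity of Aubry sets on surfaces.} Invent. Math., {\bf 200} (2015), 201--261.

\bibitem{EG} {\sc L.C. Evans \& D. Gomes:} {\em Effective Hamiltonians and averaging for Hamiltonian dynamics I.} Arch. Ration. Mech. Anal., {\bf 157} (2001), 1--33.

\bibitem{fathi} {\sc A. Fathi:} {\em Weak KAM theorem in Lagrangian dynamics.} Preliminary version 10, Lyon (2008).

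\bibitem{FF} {\sc A. Fathi \& A. Figalli:} {\em Optimal transportation on non-compact manifolds.} Israel J. Math., {\bf 175} (2010), 1--59. arXiv:0711.4519.

\bibitem{FFR} {\sc A. Fathi, A. Figalli \& L. Rifford:} {\em On the Hausdorff dimension of the Mather quotient.} Comm. Pure Appl. Math., {\bf 62} (2009), 445--500.

\bibitem{FR} {\sc A. Figalli \& L. Rifford:} {\em Closing Aubry sets I, II.} Comm. Pure Appl. Math., {\bf 68} (2015), 210--285 and 345--412.

\bibitem{FH} {\sc T. Fisher \& B. Hasselblatt:} {\em Hyperbolic flows.} Zurich Lectures in Advanced Mathematics, EMS (2019).

\bibitem{furman} {\sc A. Furman:} {\em On the multiplicative ergodic theorem for uniquely ergodic systems.} Ann. Inst. H. Poincar\'e Probab. Statist., {\bf 33} (1997), 797--815.

\bibitem{GSZ} {\sc R. Gao, W. Shen \& R. Zhang:} {\em Typicality of periodic optimization over an expanding circle map.} Preprint (2025).

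\bibitem{HLMXZ} {\sc W. Huang, Z. Lian, X. Ma, L. Xu \& Y. Zhang:} {\em Ergodic optimization theory for Axiom A flows.} Preprint (2019).

\bibitem{HO} {\sc B.R. Hunt \& E. Ott:} {\em Optimal periodic orbits of chaotic systems.} Phys. Rev. Lett., {\bf 76} (1996), 2254--2257.

\bibitem{katok} {\sc A. Katok:} {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ. Math. IH\'ES, {\bf 51} (1980), 137--173.

\bibitem{mane} {\sc R. Ma\~n\'e:} {\em Generic properties and problems of minimizing measures of Lagrangian systems.} Nonlinearity, {\bf 9} (1996), 273--310.

\bibitem{massart} {\sc D. Massart:} {\em On Aubry sets and Mather's action functional.} Israel J. Math., {\bf 134} (2003), 157--171.

\bibitem{mather} {\sc J.N. Mather:} {\em Action minimizing invariant measures for positive definite Lagrangian systems.} Math. Z., {\bf 207} (1991), 169--207.

\bibitem{mccann} {\sc R.J. McCann:} {\em Polar factorization of maps on Riemannian manifolds.} Geom. Funct. Anal., {\bf 11} (2001), 589--608.

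\bibitem{SX} {\sc T. Shi \& J. Xue:} {\em On Aubry's completeness conjecture.} arXiv:2605.00305.

\end{thebibliography}
\end{document}
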